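\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[round,authoryear]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\DeclareMathOperator*{\argmax}{arg\,max}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\He}{\mathrm{He}}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Wcal}{\mathcal W}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\Jcal}{\mathcal J}
\newcommand{\Ghat}{\widehat G}
\newcommand{\khat}{\widehat k}
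\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\near}{\sum\nolimits'}

\title{\bfseries Instance-Optimal Sparsity of Ordinary and Reweighted\\ NPMLEs for Gaussian Mixtures in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The nonparametric maximum likelihood estimator (NPMLE) of a Gaussian location mixture chooses its own number of components. Jiang (2026) bounded this number by $O\{(\log n/\log\log n)^d+\log n\}$ for a randomly reweighted likelihood on a compact parameter set. Han, Shen and Wu (2026) obtained the optimal worst-case order for the ordinary NPMLE on a cube, and boundedness in probability for finite mixtures. We determine the order at every true mixing distribution. Let $\kappa_n$ be the minimum, over finite mixtures, of the number of components plus $n$ times the squared Hellinger distance to the true density. In every dimension and on every compact parameter set, both the number of atoms of the NPMLE and $n$ times its squared Hellinger loss lie between two constant multiples of $\kappa_n$, up to an additive term with exponential tails. The constants depend only on the dimension and the radius of the parameter set. The same holds for Gamma weights of any concentration $\alpha$, with $n$ replaced by $n\alpha/(1+\alpha)$. The proof combines a separation-free bound on the local dimension of the model with a change of variables for the observations.
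\end{abstract}

\section{Introduction}\label{sec:intro}

Let $K\subset\RR^d$ be compact, let $\Pcal(K)$ be the set of probability measures on $K$, and let $\phi$ be the standard Gaussian density on $\RR^d$. We observe an independent sample $X_1,\ldots,X_n$ from $f_*=f_{G^*}$, where $G^*\in\Pcal(K)$ and
\[
 f_G(x)=\int\phi(x-\theta)\,dG(\theta).
\]
Given weights $w_i\ge0$, a weighted NPMLE is any
\begin{equation}\label{eq:npmle}
 \Ghat_w\in\argmax_{G\in\Pcal(K)}L_w(G),\qquad L_w(G)=\sum_{i=1}^nw_i\log f_G(X_i).
\end{equation}
Equal weights give the ordinary NPMLE $\Ghat_0$ of \citet{kw}. Independent $\mathrm{Gamma}(\alpha,\alpha)$ weights give the reweighted NPMLE of \citet{jiang}, and $\alpha=1$ corresponds to the Bayesian bootstrap \citep{rubin}. Nothing in \eqref{eq:npmle} penalizes the number of atoms, and we ask how many atoms the solution has.

Some maximizer always has at most $n$ atoms \citep{lindsay83}. On the line, \citet{pw} proved that the unconstrained NPMLE has $O(\log n)$ atoms under sub-Gaussian mixing. In higher dimensions it is almost surely unique \citep{wang}, but the radius of the data does not bound its number of atoms \citep{ps}. Put $\ell_n=\log n/\log\log n$. For arbitrary compact $K$ and suitably large $\alpha$, \citet{jiang} showed that with probability $1-O(n^{-b})$ the reweighted NPMLE is unique, has $O(\ell_n^d+\log n)$ atoms, and has squared Hellinger loss $O(\ell_n^d\log n/n)$. For the ordinary NPMLE on a cube, \citet{hsw} proved the bound $O_\PP(\ell_n^d)$, which is optimal in the worst case, and the bound $O_\PP(1)$ for each fixed finitely supported $G^*$. On a general compact set, their first bound covers the interior atoms.

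The statistical theory has a similar shape. Sharp worst-case Hellinger rates were obtained for various classes by \citet{chenwu}, \citet{hm} and \citet{wangli}. For a mixture of $k$ components, \citet{sg} give the rate $k(\log n)^{d+1}/n$, and \citet{zv} give $O_\PP(1/n)$ when $G^*$ is fixed and $K$ is compact. These results do not say how the support size depends on $k$, or what it is when $G^*$ lies between the finite and the worst case, for instance on a circle.

Our answer is expressed through the \emph{oracle size}
\begin{equation}\label{eq:kappa}
 \kappa_n=\kappa_n(G^*)=\min_{G\in\Pcal(K)}\bigl\{\#\supp(G)+nH^2(f_G,f_*)\bigr\}.
\end{equation}
This is the best compromise between sparsity and accuracy available to someone who knows $G^*$. Theorem~\ref{thm:main} shows that, for $1\le q\le b\log n$ and with probability at least $1-3e^{-q}$,
\[
 C^{-1}\kappa_n-q\le\#\supp(\Ghat_0)\le C(\kappa_n+q),
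\]
and that $nH^2(f_{\Ghat_0},f_*)$ obeys the same two bounds. The constant $C$ depends only on $d$ and the radius of $K$. Since \eqref{eq:kappa} is a minimum over all of $\Pcal(K)$, no estimator with values in $\Pcal(K)$ can make the sum of the two quantities smaller than $\kappa_n$, at any $G^*$.

We always have $\kappa_n=O(\ell_n^d)$, and $\kappa_n\le k$ when $G^*$ has $k$ atoms. The theorem therefore contains the support bounds in the main theorems of \citet{jiang} and \citet{hsw}. It counts boundary atoms for every compact $K$, and it replaces $O_\PP(1)$ by a bound linear in $k$ that needs no separation and no lower bound on the masses. For the uniform law on a sphere or cube of dimension $d_0$, it gives the exact order $\ell_n^{d_0}$. For the reweighted NPMLE, it removes the additive $\log n$ from the worst-case support bound, sharpens the Hellinger bound, and allows every concentration $\alpha$ for which $n\alpha/(1+\alpha)$ is large.

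The proof has two parts. The first shows that near any mixture with $k$ atoms the model has effective dimension $O(k)$. We view a mixture as a Hankel operator, in the spirit of moment matrices \citep{lindsay89}, and remove the span of the $k$ atoms, as in low-rank matrix recovery \citep{rfp}. Positivity of what remains controls all derivatives.

The second part adapts an idea of \citet{jiang}: each atom forces a direction of curvature in the maximized log-likelihood, and a change of variables converts curvature into an exponential bound. Related identities between degrees of freedom and dimensions of faces go back to \citet{mw}. Jiang changes variables in the weights. We move the observations instead, along vector fields that imitate a change of weights. This detects only directions of low polynomial degree, and a second application of the same device shows that no other directions occur. Low-degree polynomial approximation also plays a central role in \citet{chenwu} and \citet{hsw}.

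Section~\ref{sec:model} states the results. Section~\ref{sec:local} gives the local dimension bound, Section~\ref{sec:cov} gives the change of variables, and Section~\ref{sec:disc} lists limitations. The appendices contain the proofs.

\paragraph{Notation.}
We write $H^2(f,g)=\int(\sqrt f-\sqrt g)^2$. The Euclidean norm and the order of a multi-index are both denoted by $|\cdot|$. Unless stated otherwise, $\norm\cdot$ and $\ip\cdot\cdot$ refer to $L^2(f_*)$. For a finite signed measure $\mu$ on $K$, put
\[
 f_\mu=\phi*\mu,\qquad u_\mu=f_\mu/f_*,\qquad \mu_\gamma=\int\theta^\gamma\,d\mu(\theta).
\]
For $G\in\Pcal(K)$, put $\chi(G)=\norm{u_G-1}$, so that $H(f_G,f_*)\le\chi(G)$. The Hermite polynomials $\He_\gamma$ are orthogonal in $L^2(\phi)$ with squared norms $\gamma!$, and $f_\mu/\phi=\sum_\gamma\mu_\gamma\He_\gamma/\gamma!$. In particular, $u_\mu$ determines $\mu$.

\section{Model, weighted NPMLE, and main results}\label{sec:model}

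\subsection{Gaussian location mixtures and the oracle size}

\begin{assumption}\label{ass}
The dimension $d\ge1$ and the radius $S\ge1$ are fixed, $K$ is a nonempty compact subset of the ball $B(0,S)$, and the data are i.i.d.\ from $f_*=f_{G^*}$ with $G^*\in\Pcal(K)$.
\end{assumption}

This assumption is in force throughout. Unless stated otherwise, the constants $C,c$ depend only on $d$ and $S$. The minimum in \eqref{eq:kappa} is attained, because the measures with at most $k$ atoms form a weakly compact set. We use the same definition with any real $N>0$ in place of $n$, and note that $\kappa_N\le\kappa_{2N}\le2\kappa_N$. The next result evaluates $\kappa_N$ by standard moment arguments; for the full-dimensional case see \citet{mwy}.

\begin{proposition}[Size of the oracle]\label{prop:kappa}
The following hold for large $N$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\kappa_N\le\min\{\#\supp(G^*),\,C\ell_N^d\}$. If $G^*$ has infinite support, then $\kappa_N\to\infty$.
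\item If $G^*$ is carried by a real algebraic set of dimension $d_0$, then $\kappa_N=O(\ell_N^{d_0})$.
\item If an orthogonal projection of $G^*$ onto a $d_0$-dimensional subspace dominates a positive multiple of Lebesgue measure on some cube, then $\kappa_N\ge c(G^*)\ell_N^{d_0}$ with $c(G^*)>0$.
\end{enumerate}
\end{proposition}

\subsection{The weighted NPMLE}

Rescaling the weights does not affect \eqref{eq:npmle}, so we may normalize any nonzero weight vector by
\begin{equation}\label{eq:N}
 \sum_iw_i=\sum_iw_i^2=:N.
\end{equation}
Then $N$ is the usual effective sample size. We call the weights \emph{admissible} if they are deterministic and nonnegative, satisfy \eqref{eq:N}, and obey $\max_iw_i\le(\log N)^2$. No relation between $n$ and $N$ is assumed. The ordinary NPMLE has $w_i=1$ and $N=n$.

\subsection{The two-sided sparsity and accuracy theorem}

\begin{theorem}[Uniqueness, oracle sparsity and oracle accuracy]\label{thm:main}
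There is a constant $C=C(d,S)$ and, for every $b\ge1$, there are $C_b$ and $N_0$ depending only on $d,S,b$, such that the following holds for all admissible weights with $N\ge N_0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item With probability at least $1-N^{-b}$, the maximizer $\Ghat_w$ is unique and
\[
 \#\supp(\Ghat_w)\le C_b\Bigl(\frac{\log N}{\log\log N}\Bigr)^d.
\]
\item For each $1\le q\le b\log N$, with probability at least $1-3e^{-q}$, the conclusion of \textup{(i)} holds and
\[
 C^{-1}\kappa_N(G^*)-q\le\#\supp(\Ghat_w)\le C\{\kappa_N(G^*)+q\}.
\]
\item On the event in \textup{(ii)},
\[
 C^{-1}\kappa_N(G^*)-q\le NH^2(f_{\Ghat_w},f_*)\le C\{\kappa_N(G^*)+q\}.
\]
\end{enumerate}
\end{theorem}

The statement is uniform, so $K$ and $G^*$ may vary with the sample size. For the ordinary NPMLE it has the following consequences.

\begin{corollary}[Adaptation of the ordinary NPMLE]\label{cor:ordinary}
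If $G^*$ has at most $k$ atoms, $n\ge N_0$ and $1\le q\le b\log n$, then $\#\supp(\Ghat_0)\le C(k+q)$ with probability at least $1-3e^{-q}$. For fixed $G^*$, the number of atoms is bounded in probability if and only if $G^*$ is finitely supported. If $G^*$ satisfies both \textup{(b)} and \textup{(c)} of Proposition~\ref{prop:kappa} with $d_0\ge1$, then the number of atoms lies between two positive multiples of $\ell_n^{d_0}$ with probability tending to one.
\end{corollary}

For random weights we also bound the two measures of distance to the ordinary fit used by \citet{jiang},
\[
 \Delta L_n(G)=\sum_i\log\frac{f_{\Ghat_0}(X_i)}{f_G(X_i)},\qquad
 D_n(G)=\sum_i\Bigl\{\log\frac{f_{\Ghat_0}(X_i)}{f_G(X_i)}\Bigr\}^2.
\]

\begin{corollary}[Gamma weights of every concentration]\label{cor:gamma}
Let $\alpha>0$, let $W_1,\ldots,W_n$ be i.i.d.\ $\mathrm{Gamma}(\alpha,\alpha)$ and independent of the data, and put $n_\alpha=n\alpha/(1+\alpha)$. Theorem~\ref{thm:main} holds for $\Ghat_W$, after enlarging the constants, with $n_\alpha$ in place of $N$ and $4e^{-q}$ in place of $3e^{-q}$. If also $1\le\alpha\le n^b$, then with probability at least $1-8e^{-q}$,
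\[
 \Delta L_n(\Ghat_W)+D_n(\Ghat_W)\le C\,\frac{\kappa_n(G^*)+q}{\alpha}.
\]
\end{corollary}

With $\alpha=(\ell_n^d+\log n)\log n$ and $q$ of order $\log n$, this implies parts (i), (iii) and (iv) of Theorem~1 of \citet{jiang}; part (ii) there concerns the weights alone. The choice $\alpha=1$ shows that a Bayesian bootstrap draw loses only a constant factor.

\section{A local dimension bound at finite mixtures}\label{sec:local}

If $G_0$ has $k$ atoms, every difference $G-G_0$ is nonnegative outside $k$ points. This sign constraint alone confines $u_{G-G_0}$ to $O(k)$ dimensions, up to a small relative error.

\begin{theorem}[Local dimension]\label{thm:width}
Let $F\subset K$ have at most $k$ points, where $k\ge1$. There are subspaces $\Wcal_1\subset\Wcal_2\subset\cdots$ of $L^2(f_*)$ with $\dim\Wcal_j\le Ckj^{d+1}$ such that
\[
 \dist(u_\mu,\Wcal_j)\le C2^{-j}\norm{u_\mu}
\]
for every $j\ge1$ and every finite signed measure $\mu$ on $K$ that is nonnegative on $K\setminus F$.
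\end{theorem}

The constant does not depend on $F$, and $F$ need not be related to $G^*$. Because the error is relative and decays geometrically, chaining loses no logarithm.

\begin{lemma}[Chaining]\label{lem:chain}
Let $\xi$ be a random element of a fixed subspace of $L^2(f_*)$ of dimension at most $(\log N)^d$. Suppose that, for every $h\in L^2(f_*)$,
\begin{equation}\label{eq:subg}
 \PP\{|\ip\xi h|>3\sqrt z\,\norm h\}\le2e^{-z},\qquad1\le z\le N^{1/2}.
\end{equation}
Let $G_0\in\Pcal(K)$ have at most $k$ atoms and let $1\le q\le N^{1/4}$. If $N$ is large, then with probability at least $1-e^{-q}$,
\[
 |\ip\xi{u_G-u_{G_0}}|\le C\sqrt{k+q}\,\norm{u_G-u_{G_0}}\qquad\text{for all }G\in\Pcal(K).
\]
\end{lemma}

\section{Sparsity from the randomness of the data}\label{sec:cov}

Fix $b\ge1$ and admissible weights, and take $N$ large. The symbols $O(\cdot)$, $o(1)$ and $N^{o(1)}$ denote deterministic bounds depending only on $N,d,S,b$. Set
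\begin{gather*}
 b'=b+10,\qquad\delta=1/100,\qquad r=N^{-1/2+\delta},\qquad\Gcal=\{G\in\Pcal(K):\chi(G)\le r\},\\
 T=C_T\sqrt{\log N},\qquad m=\lceil C_m\ell_N\rceil,\qquad M=\bigl\lceil\log N/\sqrt{\log\log\log N}\,\bigr\rceil.
\end{gather*}
The constants $C_T,C_m$ depend on $d,S,b$. We choose $C_T$ so that $\int_{|x|>T}e^{|x|^2/3}f_*\le N^{-2b'}$, and $C_m$ is chosen in Lemma~\ref{lem:hermite}. Note that $m=o(M)$ and $C^M=N^{o(1)}$.

\subsection{Polynomial approximation and localization}

Let
\[
 \Ecal_j=\operatorname{span}\{\He_\gamma\,\phi/f_*:1\le|\gamma|\le j\},\qquad
 u_\mu^{(j)}=\frac\phi{f_*}\sum_{1\le|\gamma|\le j}\frac{\mu_\gamma}{\gamma!}\He_\gamma,\qquad
 h_G=u^{(m)}_{G-G^*}.
\]
Then $D:=\dim\Ecal_M\le(\log N)^d$. We measure smooth functions and vector fields in the norm
\[
 [g]=\max_{|\beta|\le3}\Bigl\{\sup_{|x|\le4T}|\partial^\beta g(x)|+\sup_xe^{-|x|^2/8}|\partial^\beta g(x)|\Bigr\},
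\]
which satisfies $\norm g\le C[g]$.

\begin{lemma}[Hermite estimates]\label{lem:hermite}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $h=p\phi/f_*$ for a polynomial $p$ of degree at most $j$, then
\[
 3^{-j}\norm p_{L^2(\phi)}\le\norm h_{L^1(f_*)}\le\norm h\le C3^{j/2}\norm p_{L^2(\phi)}.
\]
\item There is a linear map $h\mapsto V_h$ from $\Ecal_M$ to smooth vector fields such that $\dv(f_*V_h)=-f_*h$ and $[h]+[V_h]\le N^{o(1)}\norm h$. With
$Q(h,h')=\tr(\nabla V_h\nabla V_{h'})-V_h^\top(\nabla^2\log f_*)V_{h'}$, we have
\[
 \int(V_h\cdot\nabla h')f_*=\int Q(h,h')f_*=\ip h{h'}.
\]
\item For $C_m$ large enough, $[u_G-1-h_G]\le N^{-b'}$ for all $G\in\Pcal(K)$. If $\mu(K)=0$ and $|\mu_\gamma|\le\rho^{|\gamma|}$ for all $\gamma$, where $\rho=O(\sqrt m)$, then $[u_\mu-u_\mu^{(M)}]\le N^{-b'}$.
\item If $G\in\Pcal(K)$ and $H(f_G,f_*)\le r$, then $\chi(G)^2\le5H^2(f_G,f_*)+N^{-2}$.
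\end{enumerate}
\end{lemma}

By (b), moving each observation along $V_h$ multiplies its density by $1+h$ to first order. This is how motion of the data imitates reweighting.

For a dataset $x=(x_1,\ldots,x_n)$, call an index \emph{far} if $|x_i|>T$, and write $\near$ for a sum over the other indices. Let $\Omega$ be the set of datasets such that, for all unit vectors $h,h'\in\Ecal_M$,
\begin{equation}\label{eq:omega1}
 \sum_{i\ \mathrm{far}}w_ie^{|x_i|^2/3}\le N^{-b'},\qquad
 \Bigl|\near w_ih(x_i)\Bigr|\le\frac{N^{1/2+\delta}}{10},
\end{equation}
and each of
\begin{equation}\label{eq:omega2}
 \frac1N\near w_i(hh')(x_i),\qquad
 \frac1N\near w_i^2(V_h\cdot\nabla h')(x_i),\qquad
 \frac1N\near w_i^2Q(h,h')(x_i)
\end{equation}
is within $N^{-2/5}$ of $\ip h{h'}$. Put $Z(G)=\near w_ih_G(x_i)$. Call a function $u$ \emph{regular} if $[u-h]\le\norm u/N$ for some $h\in\Ecal_M$.

\begin{lemma}[Localization]\label{lem:loc}
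We have $\PP(X\notin\Omega)\le N^{-b}/2$. For every $x\in\Omega$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item every maximizer $G$ satisfies $\chi(G)<r/2$ and $N\chi(G)^2\le2Z(G)+1$;
\item if $G\in\Gcal$ and $u$ is regular, then $\sum_iw_i(u/u_G)(x_i)^2=\{1+O(N^{-2/5})\}N\norm u^2$.
\end{enumerate}
\end{lemma}

\subsection{Curvature and change of variables}

The directions in which $G$ can be perturbed with both signs form the space
\[
 \Ucal_G=\{u_\mu:\mu(K)=0,\ \mu\text{ has a bounded density with respect to }G\}.
\]
It has dimension $k-1$ when the support of $G$ has $k$ points. The next result says that a large space of this kind is unlikely, unless the fit is far from the truth.

\begin{proposition}[Determinant bound]\label{prop:cov}
Let $\Pi$ be the orthogonal projection onto a subspace $\mathcal F\subset\Ecal_M$, and let $1\le\omega\le N^\delta$, $\Lambda\in\RR$ and $\Gamma>0$. Let $\Acal\subset\Omega$ be Lebesgue measurable. Suppose that each $x\in\Acal$ admits a maximizer $G$ and a finite-dimensional space $U\subset\Ucal_G$ of regular functions, with orthogonal projection $\Pi_U$, such that
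\[
 \omega\near w_i(\Pi h_G)(x_i)+\frac{N\omega^2}2\norm{\Pi h_G}^2\le\Lambda,\qquad
 \det(I+\omega\Pi\Pi_U\Pi)\ge\Gamma.
\]
Then $\PP(X\in\Acal)\le2e^\Lambda/\Gamma$.
\end{proposition}

\subsection{Excluding directions of high degree}

Proposition~\ref{prop:cov} sees only regular directions. These need not exhaust $\Ucal_G$: many atoms on a line, for example, carry a signed measure whose first $M$ moments vanish. However, multiplying such a measure by monomials produces directions of every intermediate degree. On $\Ecal_M\ominus\Ecal_m$ we have $\Pi h_G=0$, so $\omega$ can be polynomially large at no cost. A bounded number of intermediate directions is then already very unlikely.

\begin{proposition}[Low degree and uniqueness]\label{prop:tame}
With probability at least $1-N^{-b}$, the data lie in $\Omega$, the maximizer $G$ is unique, it has $O(m^d)$ atoms, and every element of $\Ucal_G$ is regular.
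\end{proposition}

Theorem~\ref{thm:main} follows by comparing three quantities. Proposition~\ref{prop:cov} bounds the number of atoms in terms of the loss and the score $Z$. Lemma~\ref{lem:chain}, applied at the oracle mixture, bounds the loss and the score in terms of $\kappa_N$. Applied at the best approximation with as many atoms as the fit, it bounds them in terms of the number of atoms.

\section{Discussion}\label{sec:disc}

On a compact parameter set, unpenalized maximum likelihood performs model selection as well as the oracle \eqref{eq:kappa}, up to a constant. Neither randomness nor concentration of the weights is needed. Parts (ii) and (iii) of Theorem~\ref{thm:main} also give $NH^2(f_{\Ghat_w},f_*)\le C\{\#\supp(\Ghat_w)+q\}$, so the number of fitted atoms is an observable bound on the loss.

Our argument uses correct specification and a fixed radius $S$. It does not cover the unconstrained NPMLE, and it does not replace the bounds of \citet{jiang} that hold conditionally on an arbitrary dataset of radius $O(\sqrt{\log n})$. We do not identify leading constants or limit laws, and we have not tried to make $N_0$ small.

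\begin{thebibliography}{99}
\bibitem[Chen and Wu(2026)]{chenwu} J.~Chen and Y.~Wu. Sharp regret--Hellinger bounds for Gaussian empirical Bayes via polynomial approximation. arXiv:2605.02070, 2026.
\bibitem[Han et~al.(2026)]{hsw} Y.~Han, Y.~Shen and Y.~Wu. Self-regularization and structural adaptation of NPMLE for Gaussian mixture models in all dimensions. arXiv:2610.40566, 2026.
\bibitem[Hayman(1974)]{hayman} W.~K. Hayman. The local growth of power series: a survey of the Wiman--Valiron method. \emph{Canad. Math. Bull.}, 17:317--358, 1974.
\bibitem[Hundrieser and Manole(2026)]{hm} S.~Hundrieser and T.~Manole. Minimax optimality of the NPMLE for Gaussian mixtures in Hellinger distance. arXiv:2610.30109, 2026.
\bibitem[Janson(1997)]{janson} S.~Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.
\bibitem[Jiang(2026)]{jiang} H.~Jiang. Polylogarithmic sparsity of randomly reweighted NPMLEs for Gaussian mixtures. arXiv:2610.01088, 2026.
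\bibitem[Kiefer and Wolfowitz(1956)]{kw} J.~Kiefer and J.~Wolfowitz. Consistency of the maximum likelihood estimator in the presence of infinitely many incidental parameters. \emph{Ann. Math. Statist.}, 27:887--906, 1956.
\bibitem[Lindsay(1983)]{lindsay83} B.~G. Lindsay. The geometry of mixture likelihoods: a general theory. \emph{Ann. Statist.}, 11:86--94, 1983.
\bibitem[Lindsay(1989)]{lindsay89} B.~G. Lindsay. Moment matrices: applications in mixtures. \emph{Ann. Statist.}, 17:722--740, 1989.
\bibitem[Ma et~al.(2024)]{mwy} Y.~Ma, Y.~Wu and P.~Yang. On the best approximation by finite Gaussian mixtures. arXiv:2404.08913, 2024.
\bibitem[McCann(1997)]{mccann} R.~J. McCann. A convexity principle for interacting gases. \emph{Adv. Math.}, 128:153--179, 1997.
\bibitem[Meyer and Woodroofe(2000)]{mw} M.~Meyer and M.~Woodroofe. On the degrees of freedom in shape-restricted regression. \emph{Ann. Statist.}, 28:1083--1104, 2000.
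\bibitem[Polyanskiy and Sellke(2025)]{ps} Y.~Polyanskiy and M.~Sellke. Nonparametric MLE for Gaussian location mixtures: certified computation and generic behavior. arXiv:2503.20193, 2025.
\bibitem[Polyanskiy and Wu(2020)]{pw} Y.~Polyanskiy and Y.~Wu. Self-regularizing property of nonparametric maximum likelihood estimator in mixture models. arXiv:2008.08244, 2020.
\bibitem[Recht et~al.(2010)]{rfp} B.~Recht, M.~Fazel and P.~A. Parrilo. Guaranteed minimum-rank solutions of linear matrix equations via nuclear norm minimization. \emph{SIAM Rev.}, 52:471--501, 2010.
\bibitem[Rubin(1981)]{rubin} D.~B. Rubin. The Bayesian bootstrap. \emph{Ann. Statist.}, 9:130--134, 1981.
\bibitem[Saha and Guntuboyina(2020)]{sg} S.~Saha and A.~Guntuboyina. On the nonparametric maximum likelihood estimator for Gaussian location mixture densities with application to Gaussian denoising. \emph{Ann. Statist.}, 48:738--762, 2020.
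\bibitem[Wang(2026)]{wang} H.~Wang. Almost-sure uniqueness of the Gaussian location NPMLE. arXiv:2609.23903, 2026.
\bibitem[Wang and Li(2026)]{wangli} X.~Wang and Z.~Li. Sharp Hellinger risk of the multivariate Gaussian NPMLE. arXiv:2611.31728, 2026.
\bibitem[Zhang and Volgushev(2026)]{zv} Y.~Zhang and S.~Volgushev. Adaptivity of the NPMLE to finitely discrete mixing distributions in Gaussian/Poisson mixtures. arXiv:2604.12087, 2026.
\end{thebibliography}

\appendix

\section{Proofs of the main results}\label{app:main}

This appendix derives the results of Section~\ref{sec:model} from those of Sections~\ref{sec:local} and~\ref{sec:cov}. We repeatedly use the bound
\begin{equation}\label{eq:ratio}
 e^{-S|x|-S^2/2}\le f_G(x)/\phi(x)\le e^{S|x|},\qquad G\in\Pcal(K),
\end{equation}
which implies $\chi(G)\le C$. The function $\psi=\log(f_*/\phi)$ is convex and $S$-Lipschitz. Its derivatives of any fixed positive order are bounded, being cumulants of probability measures on $K$. Sets of datasets defined by the existence of measures with given Borel properties are analytic, hence Lebesgue measurable.

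\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
Part (i) is contained in Proposition~\ref{prop:tame}. Work on its event $\Omega_1$, and write
\[
 \khat=\#\supp(\Ghat_w),\qquad\eta=\sqrt N\chi(\Ghat_w),\qquad Z=Z(\Ghat_w).
\]
By Lemma~\ref{lem:loc}(a),
\begin{equation}\label{eq:E1}
 \eta^2\le2Z+1.
\end{equation}

\emph{Step 1: the score.} Define $\xi\in\Ecal_m$ by
\[
 \ip\xi h=N^{-1/2}\sum_iw_i\bigl\{h(X_i)1_{\{|X_i|\le T\}}-\EE\,h(X_i)1_{\{|X_i|\le T\}}\bigr\},\qquad h\in\Ecal_m.
\]
The variance is at most $\norm h^2$ by \eqref{eq:N}, and each term is at most $N^{-1/2+o(1)}\norm h$ in absolute value. Bernstein's inequality gives \eqref{eq:subg} on $\Ecal_m$, hence on $L^2(f_*)$ by projection. Since $\int h_Gf_*=0$ and $\norm\xi\le N^{1/2+o(1)}$, the choice of $T$ and Lemma~\ref{lem:hermite}(c) give
\[
 Z(G)=\sqrt N\ip\xi{u_G-1}+o(1)\qquad\text{uniformly over }G\in\Pcal(K).
\]
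Let $G_k$ be a deterministic minimizer of $\chi$ among the members of $\Pcal(K)$ with at most $k$ atoms. For each $k\le N^{1/5}$, apply Lemma~\ref{lem:chain} at $G_k$ and \eqref{eq:subg} to $u_{G_k}-1$, both at level $q+k+2$. The total failure probability is at most $3\sum_{k\ge1}e^{-q-k-2}\le e^{-q}$. Otherwise,
\begin{equation}\label{eq:E2}
 |Z|\le C\sqrt{k+q}\,\{\eta+\sqrt N\chi(G_k)\}+1\qquad\text{for all }k\le N^{1/5}.
\end{equation}

\emph{Step 2: the number of atoms.} Let $\Acal_k\subset\Omega_1$ be the event that $\khat=k$ and $Z+N\norm{h_{\Ghat_w}}^2/2\le k/4$. Apply Proposition~\ref{prop:cov} with $\mathcal F=\Ecal_M$, $\omega=1$ and $U=\Ucal_{\Ghat_w}$. The space $U$ has dimension $k-1$, and regularity gives $\norm{\Pi u}^2\ge0.9\norm u^2$ on it. We may thus take $\Gamma=1.9^{k-1}$, which yields $\PP(\Acal_k)\le4e^{-k/3}$. The sum over $k\ge3q+12$ is at most $e^{-q}$. Since $N\norm{h_{\Ghat_w}}^2=\eta^2+o(1)$, outside these events we have
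\begin{equation}\label{eq:E3}
 \khat\le C(|Z|+\eta^2+q).
\end{equation}
As $N^{-b}\le e^{-q}$, the bounds \eqref{eq:E1}--\eqref{eq:E3} hold together with probability at least $1-3e^{-q}$.

\emph{Step 3: upper bounds.} Let $G^\circ$ attain $\kappa_N$ and have $k$ atoms. By Proposition~\ref{prop:kappa}(a), $k\le N^{1/5}$ and $H(f_{G^\circ},f_*)\le r$. Lemma~\ref{lem:hermite}(d) gives $k+N\chi(G_k)^2\le6\kappa_N$. Now \eqref{eq:E1} and \eqref{eq:E2} imply
\begin{equation}\label{eq:E4}
 \eta^2+|Z|\le C(\kappa_N+q).
\end{equation}
Together with \eqref{eq:E3} and $H\le\chi$, this proves both upper bounds.

\emph{Step 4: lower bounds.} Take $k=\khat$ in \eqref{eq:E2}, which is allowed by part (i). By definition $\sqrt N\chi(G_{\khat})\le\eta$, so
\[
 |Z|\le C(\khat+q)^{1/2}\eta+1.
\]
Substitution in \eqref{eq:E1} gives $\eta^2\le C(\khat+q)$, and substitution in \eqref{eq:E3} gives $\khat\le C(\eta^2+q)$. The fit competes in \eqref{eq:kappa}, so $\kappa_N\le\khat+\eta^2$. Hence $\kappa_N\le C(\khat+q)$ and $\kappa_N\le C(\eta^2+q)$. Finally, $\eta^2\le5NH^2(f_{\Ghat_w},f_*)+1$ by Lemma~\ref{lem:hermite}(d).
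\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:ordinary}]
Combine Theorem~\ref{thm:main}(ii) with Proposition~\ref{prop:kappa}. For the second assertion take $q$ fixed and large. For the third take $q$ to be a small multiple of $\ell_n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gamma}]
\emph{Admissibility.} Put $\vartheta=\alpha/(1+\alpha)$ and $Y_i=\vartheta W_i$. Then $\EE Y_i=\EE Y_i^2=\vartheta$, and $\EE Y_i^p\le(p-1)!\,\vartheta$ for every integer $p\ge1$. In particular, $\EE(e^{Y_i/2}-1)\le\vartheta$. By the inequalities of Rosenthal and Markov, with probability $1-O(n_\alpha^{-b-1})$ both $\sum Y_i$ and $\sum Y_i^2$ lie in $[0.9n_\alpha,1.1n_\alpha]$, and $\max Y_i\le2(b+2)\log n_\alpha$. The weights $w_i=Y_i\sum_jY_j/\sum_jY_j^2$ are then admissible, with $n_\alpha/2\le N\le2n_\alpha$. Apply Theorem~\ref{thm:main} conditionally on them, with $b+1$ in place of $b$.

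\emph{Distance to the ordinary fit.} Let $1\le\alpha\le n^b$. Intersect the events just used with those in the proof of Theorem~\ref{thm:main} for unit weights, and take the scales of Section~\ref{sec:cov} at $N=n$. By \eqref{eq:omega1} no index is far, and by \eqref{eq:E4} both fits lie in $\Gcal$. Put
\[
 h=h_{\Ghat_W}-h_{\Ghat_0},\qquad v_i=f_{\Ghat_W}(X_i)/f_{\Ghat_0}(X_i)-1,\qquad R=\sum_i(W_i-1)v_i.
\]
Lemma~\ref{lem:hermite} gives $u_{\Ghat_0}(X_i)=1+o(1)$ and $v_i=h(X_i)/u_{\Ghat_0}(X_i)+O(n^{-b'})=o(1)$. The first condition in \eqref{eq:omega2}, for each of the two weight vectors, gives
\begin{equation}\label{eq:vnorm}
 \sum_iv_i^2\le3n\norm h^2+n^{-b'},\qquad\sum_iW_iv_i^2\ge n\norm h^2/5-n^{-b'}.
\end{equation}

Define $\xi\in\Ecal_m$ by $\ip\xi g=\sqrt{\alpha/n}\sum_i(W_i-1)g(X_i)/u_{\Ghat_0}(X_i)$ for $g\in\Ecal_m$. For $\alpha\ge1$ we have $\log\EE e^{\lambda\sqrt\alpha(W_i-1)}\le\lambda^2$ when $|\lambda|\le1/2$. Hence \eqref{eq:subg} holds conditionally on any dataset in the unit-weight event. There $\Ghat_0$ has at most $C(\kappa_n+q)$ atoms. Apply Lemma~\ref{lem:chain} at $\Ghat_0$, and use $\sum|W_i-1|\le3n$ to bound the approximation errors. Outside a further event of probability $e^{-q}$,
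\[
 R\le C\sqrt{n(\kappa_n+q)/\alpha}\,\norm h+n^{2-b'}.
\]
Optimality of $\Ghat_0$ gives $\sum v_i\le0$. Optimality of $\Ghat_W$ and $\log(1+v_i)\le v_i-v_i^2/3$ give
\[
 \tfrac13\sum_iW_iv_i^2+\Bigl|\sum_iv_i\Bigr|\le R.
\]
With \eqref{eq:vnorm}, the last two displays imply $\sum v_i^2+|\sum v_i|\le C(\kappa_n+q)/\alpha$. This suffices, because $\Delta L_n\le|\sum v_i|+\sum v_i^2$ and $D_n\le2\sum v_i^2$.
\end{proof}

\subsection{The oracle size}

\begin{proof}[Proof of Proposition~\ref{prop:kappa}]
\emph{Upper bounds.} Let $j=\lceil C\ell_N\rceil$. By Carath\'eodory's theorem, some $G$ on $\supp(G^*)$ matches the moments of $G^*$ up to degree $j$, and has no more atoms than the dimension of the polynomials of degree at most $j$ restricted to $\supp(G^*)$. This dimension is at most $\binom{j+d}d$. On an algebraic set of dimension $d_0$ it is $O(j^{d_0})$, since the Hilbert polynomial has degree $d_0$. With $\mu=G-G^*$ and $C$ large,
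\[
 H^4(f_G,f_*)\le\norm{f_\mu}_{L^1}^2\le\sum_\gamma\frac{\mu_\gamma^2}{\gamma!}\le4\sum_{i>j}\frac{(dS^2)^i}{i!}\le N^{-2}.
\]
The choice $G=G^*$ gives the remaining upper bound.

\emph{Lower bounds.} If $G^*$ has infinite support, compactness shows that the mixtures with at most $k$ atoms are at positive distance from $f_*$ for each $k$. Thus $\kappa_N\to\infty$.

For (c), rotate so that the projection is onto the first $d_0$ coordinates, and let the constants depend on $G^*$. Put $j=\lfloor\ell_N/4\rfloor$. If $G$ has fewer than $\binom{j+d_0}{d_0}$ atoms, a polynomial $p$ of degree at most $j$ in these coordinates vanishes on its support. Normalize its largest coefficient to have absolute value one. Expansion in Legendre polynomials on the cube, whose coefficients are at most $C^j$, gives $\int p^2\,d(G^*-G)\ge C^{-j}$. On the other hand, for $\mu=G-G^*$ and $|\gamma|\le2j$,
\[
 |\mu_\gamma|=\Bigl|\int\He_\gamma f_\mu\Bigr|\le H(f_G,f_*)\Bigl\{2\int\He_\gamma^2(f_G+f_*)\Bigr\}^{1/2}\le(Cj)^jH(f_G,f_*),
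\]
by \eqref{eq:ratio} and the hypercontractive bound $\norm{\He_\gamma}_{L^4(\phi)}\le3^{|\gamma|/2}\sqrt{\gamma!}$. Hence $NH^2(f_G,f_*)\ge N(Cj)^{-2j}\ge N^{1/3}$, and $\kappa_N\ge\min\{\binom{j+d_0}{d_0},N^{1/3}\}$.
\end{proof}

\section{Proof of the local dimension bound}\label{app:width}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Put $\nu=\phi^2/f_*=\phi e^{-\psi}$. Multiplication by $\phi/f_*$ is an isometry from $L^2(\nu)$ onto $L^2(f_*)$. It sends
\[
 g_\mu=\int e_\theta\,d\widetilde\mu(\theta),\qquad\text{where }e_\theta(x)=e^{x\cdot\theta},\quad d\widetilde\mu=e^{-|\theta|^2/2}d\mu,
\]
to $u_\mu$. We work in $L^2(\nu)$, with norm $\norm\cdot_\nu$. The space $\mathcal D$ of all $g_\mu$, for finite signed $\mu$ on $K$, is closed under differentiation.

\emph{Step 1: a Hankel embedding.} Put $\lambda(x)=\nu(2x)^{1/2}$ and $\mathcal H=L^2(\lambda)\otimes L^2(\lambda)$. Since $\psi$ is convex and $S$-Lipschitz,
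\begin{equation}\label{eq:lambda}
 e^{-|x-y|^2/2-S|x-y|}\le\frac{\lambda(x)\lambda(y)}{\nu(x+y)}\le e^{-|x-y|^2/2}.
\end{equation}
Define $\Jcal:L^2(\nu)\to\mathcal H$ by $(\Jcal g)(x,y)=g(x+y)$. Integrating \eqref{eq:lambda} with $x+y$ fixed gives
\[
 c_0\norm g_\nu^2\le\norm{\Jcal g}_{\mathcal H}^2\le C\norm g_\nu^2,\qquad c_0=c_0(d,S)>0.
\]

\emph{Step 2: removing the points of $F$.} Let $P$ be the orthogonal projection in $L^2(\lambda)$ onto the span of $\{e_\theta:\theta\in F\}$, and put $P^\perp=I-P$. For a unit vector $v\in L^2(\lambda)$, consider the operator $g\mapsto\int v(x)g(x+\cdot)\lambda(x)\,dx$ from $L^2(\nu)$ to $L^2(\lambda)$. By \eqref{eq:lambda}, its squared Hilbert--Schmidt norm is
\[
 \iint v(x)^2\lambda(x)\,\frac{\lambda(x)\lambda(y)}{\nu(x+y)}\,dy\,dx\le(2\pi)^{d/2}.
\]
Summing over an orthonormal basis of the range of $P$ gives $\norm{(P\otimes I)\Jcal}_{\mathrm{HS}}^2\le Ck$. Let $\mathcal V$ be spanned by the right singular vectors of $(P\otimes I)\Jcal$ whose squared singular values exceed $c_0/4$. Then $\dim\mathcal V\le Ck$.

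Put $A_0=(P^\perp\otimes P^\perp)\Jcal$. Because $\Jcal g$ is symmetric,
$\norm{\Jcal g}_{\mathcal H}^2\le\norm{A_0g}_{\mathcal H}^2+2\norm{(P\otimes I)\Jcal g}_{\mathcal H}^2$. Therefore
\begin{equation}\label{eq:offV}
 \norm g_\nu\le C\norm{A_0g}_{\mathcal H}\qquad\text{for }g\perp\mathcal V.
\end{equation}

\emph{Step 3: positivity controls derivatives.} For $g\in\mathcal D$, let $A_jg=(A_0\partial_{l_1}\cdots\partial_{l_j}g)_{l_1,\ldots,l_j\le d}$, an element of the direct sum $\mathcal H_j$ of $d^j$ copies of $\mathcal H$. Since $\Jcal e_\theta=e_\theta\otimes e_\theta$,
\[
 \norm{A_jg_\mu}_{\mathcal H_j}^2=\iint(\theta\cdot\theta')^j\,\ip{P^\perp e_\theta}{P^\perp e_{\theta'}}_{L^2(\lambda)}^2\,d\widetilde\mu(\theta)\,d\widetilde\mu(\theta').
\]
The integrand vanishes if $\theta$ or $\theta'$ lies in $F$. If $\mu\ge0$ on $K\setminus F$, the measure is nonnegative on the rest of $K\times K$, and so
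\begin{equation}\label{eq:positive}
 \norm{A_jg_\mu}_{\mathcal H_j}\le S^j\norm{A_0g_\mu}_{\mathcal H}\le CS^j\norm{g_\mu}_\nu.
\end{equation}

\emph{Step 4: a Poincar\'e inequality.} We claim that there is a subspace $\mathcal V'$ of dimension at most $C$ such that
\begin{equation}\label{eq:poincare}
 \norm g_\nu\le(2S)^{-1}\norm{\nabla g}_\nu\qquad\text{for }g\in\mathcal D,\ g\perp\mathcal V'.
\end{equation}
The identity $\int\dv(xg^2\nu)=0$ and the bound $-x\cdot\nabla\log\nu\ge|x|^2-S|x|$ give
\[
 \int|x|^2g^2\nu\le C(\norm g_\nu^2+\norm{\nabla g}_\nu^2).
\]
Partition $[-R,R]^d$ into cubes of side $\epsilon\le c/R$, on each of which $\nu$ varies by a factor of at most two. Let $\mathcal V'$ be spanned by their indicators. For $g\perp\mathcal V'$, the ordinary Poincar\'e inequality on each cube and the last display give
\[
 \norm g_\nu^2\le C\epsilon^2\norm{\nabla g}_\nu^2+CR^{-2}(\norm g_\nu^2+\norm{\nabla g}_\nu^2).
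\]
Taking $R$ large and then $\epsilon$ small proves \eqref{eq:poincare}.

\emph{Step 5: the subspaces.} Let $\mathcal Z_j$ consist of the $g\in\mathcal D$ with $\partial^\beta g\perp\mathcal V'$ for $|\beta|<j$ and $\partial^\beta g\perp\mathcal V$ for $|\beta|=j$. Its codimension in $\mathcal D$ is at most $Ckj^d$. Applying \eqref{eq:poincare} $j$ times and then \eqref{eq:offV} gives
\[
 \norm g_\nu\le C(2S)^{-j}\norm{A_jg}_{\mathcal H_j},\qquad g\in\mathcal Z_j.
\]
The map $A_jg\mapsto g$ is thus well defined on $A_j\mathcal Z_j$. Extend it by continuity, and by zero on the orthogonal complement, to an operator $B_j:\mathcal H_j\to L^2(\nu)$ of norm at most $C(2S)^{-j}$. The linear map $I-B_jA_j$ on $\mathcal D$ vanishes on $\mathcal Z_j$, so its range has dimension at most $Ckj^d$. By \eqref{eq:positive}, the distance from $g_\mu$ to this range is at most
\[
 \norm{B_jA_jg_\mu}_\nu\le C2^{-j}\norm{g_\mu}_\nu.
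\]
Take $\Wcal_j$ to be the image in $L^2(f_*)$ of the sum of the first $j$ ranges.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
Apply Theorem~\ref{thm:width} with $F=\supp(G_0)$. Let $\Pi_j$ be the projection onto $\Wcal_j$ for $1\le j\le j_0=\lceil\log N\rceil$, and put $\Pi_0=0$ and $\Pi_{j_0+1}=I$. Let $n_j$ be the dimension of the image under $\Pi_j$ of the subspace containing $\xi$. Then $n_j\le(\log N)^d$, and $n_j\le Ckj^{d+1}$ for every $j\le j_0+1$. A $1/2$-net of the unit sphere of this image has at most $5^{n_j}$ points, so \eqref{eq:subg} gives
\[
 \PP\{\norm{\Pi_j\xi}>6(2n_j+q+j+2)^{1/2}\}\le2e^{-q-j-2}.
\]
These probabilities sum to at most $e^{-q}$. For $u=u_G-u_{G_0}$ we have $\norm{(\Pi_j-\Pi_{j-1})u}\le C2^{-j}\norm u$. Outside the exceptional events, therefore,
\[
 |\ip\xi u|\le\sum_{j=1}^{j_0+1}\norm{\Pi_j\xi}\,\norm{(\Pi_j-\Pi_{j-1})u}\le C\sqrt{k+q}\,\norm u.\qedhere
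\]
\end{proof}

\section{Hermite estimates and localization}\label{app:hermite}

\begin{proof}[Proof of Lemma~\ref{lem:hermite}]
\emph{Part (a).} Hypercontractivity gives $\norm p_{L^4(\phi)}\le3^{j/2}\norm p_{L^2(\phi)}$ \citep[Chapter~5]{janson}. The upper bound follows from $\norm h^2=\int p^2e^{-\psi}\phi$ and the Cauchy--Schwarz inequality. The lower bound follows from $\norm h_{L^1(f_*)}=\norm p_{L^1(\phi)}$ and $\norm p_{L^2}\le\norm p_{L^1}^{1/3}\norm p_{L^4}^{2/3}$.

\emph{Part (b).} Mehler's formula gives
\begin{equation}\label{eq:mehler}
 \sum_\gamma\epsilon^{|\gamma|}\frac{\He_\gamma(x)^2}{\gamma!}=(1-\epsilon^2)^{-d/2}e^{\epsilon|x|^2/(1+\epsilon)}.
\end{equation}
Thus $|p(x)|\le C\epsilon^{-M/2}e^{\epsilon|x|^2/2}\norm p_{L^2(\phi)}$ whenever $\deg p\le M$ and $0<\epsilon\le1/8$. Differentiation increases the $L^2(\phi)$ norm of $p$ by a factor of at most $\sqrt M$. The derivatives of $\phi/f_*=e^{-\psi}$ of order at most three are bounded by $Ce^{S|x|}$. Since $M=o(\log N)$ and $\epsilon$ is arbitrary, (a) gives $[h]\le N^{o(1)}\norm h$.

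For $h=\He_\gamma\phi/f_*$, let $l$ be the first index with $\gamma_l>0$, let $\mathbf e_l$ be the corresponding unit vector, and put $V_h=\mathbf e_l\He_{\gamma-\mathbf e_l}\phi/f_*$. Extend linearly. The divergence identity follows from $\partial_l(\He_{\gamma-\mathbf e_l}\phi)=-\He_\gamma\phi$. The polynomial factor of each component of $V_h$ has no larger $L^2(\phi)$ norm than that of $h$, so $[V_h]\le N^{o(1)}\norm h$.

Integration by parts gives $\int(V_h\cdot\nabla h')f_*=\ip h{h'}$. Write $V=V_h$ and $V'=V_{h'}$, and substitute $h'=-\dv V'-V'\cdot\nabla\log f_*$ on the left. The result is
\[
 -\sum_{l,l'}\int V_l\,\partial_{l'}(f_*\partial_lV'_{l'})-\int V^\top(\nabla^2\log f_*)V'f_*,
\]
and a second integration by parts turns this into $\int Q(h,h')f_*$.

\emph{Part (c).} Formula \eqref{eq:mehler} with $\epsilon=1/8$ gives $[\He_\gamma\phi/f_*]\le N^{C'}C^{|\gamma|}\sqrt{\gamma!}$, where $C'$ depends on $C_T$ but not on $C_m$. Also $\gamma!\ge\{|\gamma|/(ed)\}^{|\gamma|}$. If $\mu(K)=0$, $|\mu_\gamma|\le\rho^{|\gamma|}$ and $j/\rho^2$ is large, it follows that
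\[
 [u_\mu-u_\mu^{(j)}]\le N^{C'}\sum_{i>j}(C\rho/\sqrt i)^i\le N^{C'}(C\rho/\sqrt j)^j.
\]
For $\mu=G-G^*$, take $\rho=2S$ and $j=m$. The bound is then $N^{C'-C_m/2+o(1)}$. For $\rho=O(\sqrt m)$ and $j=M$, it is smaller than any power of $N$, because $M\log(M/m)/\log N\to\infty$.

\emph{Part (d).} We have $\norm{u_G-1}_{L^1(f_*)}\le2H(f_G,f_*)\le2r$. Parts (a)--(c) give $[u_G-1]\le N^{o(1)}r=o(1)$. Hence $(u_G-1)^2\le5(\sqrt{u_G}-1)^2$ on $B(0,T)$. By \eqref{eq:ratio} and the choice of $T$, the complement of this ball contributes at most $N^{-2}$ to $\chi(G)^2$.
\end{proof}

We record some consequences for later use. Let $G\in\Gcal$ and $t_G=\log u_G$. Let $u$ be regular, with approximant $h\in\Ecal_M$, and put $v=u/u_G$. Lemma~\ref{lem:hermite} gives $[u_G-1]\le N^{o(1)}r$. Therefore, on $B(0,4T)$,
\begin{equation}\label{eq:local}
\begin{gathered}
 |\nabla^2t_G|\le N^{o(1)}r,\qquad|\nabla t_G-\nabla h_G|\le N^{o(1)}r^2,\\
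 |v-h|+|\nabla v-\nabla h|\le N^{o(1)}r\norm u.
\end{gathered}
\end{equation}
On all of $\RR^d$, \eqref{eq:ratio} gives $|t_G(x)|\le C(1+|x|)$ and $v(x)^2\le N^{o(1)}e^{|x|^2/3}\norm u^2$.

\begin{proof}[Proof of Lemma~\ref{lem:loc}]
\emph{Probability of $\Omega$.} By Markov's inequality, the first condition in \eqref{eq:omega1} fails with probability at most $N^{1-b'}$. For the other conditions, let $h,h'$ range over an orthonormal basis of $\Ecal_M$. Each sum $\near$ has independent terms bounded by $w_iN^{o(1)}$. By Hoeffding's inequality and \eqref{eq:N}, it is within $N^{1/2+\delta/2}$ of its mean outside probability $\exp(-N^{\delta-o(1)})$. By \eqref{eq:N}, Lemma~\ref{lem:hermite}(b) and the choice of $T$, the mean is $o(1)$ in \eqref{eq:omega1} and $N\ip h{h'}+o(1)$ for the sums in \eqref{eq:omega2}. A union bound applies, and passing to arbitrary unit vectors costs a factor of at most $D=N^{o(1)}$.

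\emph{Part (a).} For $G\in\Gcal$, the far indices contribute $o(1)$ to $L_w(G)-L_w(G^*)=\sum_iw_it_G(x_i)$. At the other indices, $t_G=h_G-h_G^2/2+O(N^{o(1)}r^3)$. Both $N^{1+o(1)}r^3$ and $N^{3/5}r^2$ tend to zero, so \eqref{eq:omega2} gives
\begin{equation}\label{eq:lan}
 L_w(G)-L_w(G^*)=Z(G)-N\chi(G)^2/2+o(1).
\end{equation}
If $\chi(G)=r/2$, then by \eqref{eq:omega1} the right side is at most $N^{2\delta}(1/20-1/8)+o(1)<0$. By concavity, $L_w\ge L_w(G^*)$ on the segment from $G^*$ to any maximizer. Thus every maximizer has $\chi<r/2$, and \eqref{eq:lan} gives the second assertion.

\emph{Part (b).} The far indices contribute at most $N^{-b'+o(1)}\norm u^2$. At the others, replace $v$ by $h$ using \eqref{eq:local}, and apply \eqref{eq:omega2}.
\end{proof}

\section{The change of variables and uniqueness}\label{app:cov}

We use the following facts about a finite convex function $\varphi$ on an open ball in a Euclidean space. It has a second-order expansion at almost every point, and for every Borel function $g\ge0$,
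\begin{equation}\label{eq:area}
 \int g(\nabla\varphi(s))\det\nabla^2\varphi(s)\,ds\le\int g(s')\,ds'.
\end{equation}
These are Alexandrov's theorem and the change of variables for convex gradients; see \citet[Section~4]{mccann}.

\subsection{Proof of the determinant bound}

\begin{proof}[Proof of Proposition~\ref{prop:cov}]
\emph{Step 1: moving the data.} Put $\sigma=N^{-1/2+3\delta}$. Choose a smooth $\zeta:\RR^d\to[0,1]$ with $|\nabla\zeta|\le1$ that equals one on $B(0,2T)$ and vanishes outside $B(0,3T)$. For $s\in\mathcal F$ with $\norm s<2\sigma$ and $y\in(\RR^d)^n$, define
\[
 \Phi_s(y)_i=y_i+w_i(\zeta V_s)(y_i),\qquad
 p_y(s)=\prod_if_*(\Phi_s(y)_i)\det\{I+w_i\nabla(\zeta V_s)(y_i)\}.
\]
Each displacement and its derivative are at most $N^{o(1)}\sigma\le N^{-2/5}$. So $\Phi_s$ is a diffeomorphism, and for each $s$,
\begin{equation}\label{eq:mass}
 \int p_y(s)\,dy=1,\qquad\int1_\Acal(\Phi_s(y))\,p_y(s)\,dy=\PP(X\in\Acal).
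\end{equation}
Fix $y$ and put
\[
 \Psi(s)=\sup_{G\in\Gcal}\sum_iw_it_G(\Phi_s(y)_i),\qquad\varphi(s)=\frac{\norm s^2}2+\frac\omega N\Psi(s).
\]
The map $s\mapsto\Phi_s(y)$ is affine, and every point that moves stays in $B(0,4T)$. By \eqref{eq:local}, each function in the supremum has Hessian of norm at most $N^{1+o(1)}r\le N^{3/5}$. Hence $\varphi$ is convex.

In Steps 2 and 3, fix $s$ with $\norm s<\sigma$ such that $x=\Phi_s(y)\in\Acal$ and $\varphi$ has a second-order expansion at $s$. Let $G$ and $U$ be as in the hypothesis. By \eqref{eq:omega1}, the indices that are far for $x$ contribute only $N^{-b'+o(1)}$, times the norms involved, to each sum below. At the other indices $\zeta=1$ near $y_i$, and $|x_i-y_i|\le N^{o(1)}\sigma$.

\emph{Step 2: gradient and curvature.} Let $z\in\mathcal F$, $u=u_\mu\in U$ and $v=u/u_G$. By Lemma~\ref{lem:loc}(a), $G+\epsilon\mu\in\Gcal$ for small $|\epsilon|$. Therefore
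\begin{equation}\label{eq:touch}
 \Psi(s+\epsilon z)\ge\sum_iw_i\{t_G+\log(1+\epsilon v)\}\bigl(x_i+\epsilon w_i(\zeta V_z)(y_i)\bigr),
\end{equation}
with equality at $\epsilon=0$. Take $\mu=0$ and compare first derivatives. By \eqref{eq:local} and \eqref{eq:omega2},
\[
 \ip{\nabla\Psi(s)}z=\sum_iw_i^2(\zeta V_z)(y_i)\cdot\nabla t_G(x_i)=N\ip{h_G}z+O(N^{3/5}r)\norm z.
\]
Thus $a:=\nabla\varphi(s)-s$ satisfies
\begin{equation}\label{eq:shift}
 \norm{a-\omega\Pi h_G}=O(\omega rN^{-2/5}),\qquad\norm a\le2\omega r\le2N^{-\delta}\sigma.
\end{equation}
Comparing second derivatives in \eqref{eq:touch}, and using also Lemma~\ref{lem:loc}(b), gives
\begin{align*}
 \ip z{\nabla^2\Psi(s)z}
 &\ge-N^{3/5}\norm z^2+2\sum_iw_i^2(\zeta V_z)(y_i)\cdot\nabla v(x_i)-\sum_iw_iv(x_i)^2\\
 &\ge N\{2\ip zu-\norm u^2\}-O(N^{3/5})(\norm z^2+\norm u^2).
\end{align*}
Choose $u=\Pi_Uz$. Then $\nabla^2\varphi(s)\succeq\{1-O(\omega N^{-2/5})\}(I+\omega\Pi\Pi_U\Pi)$ on $\mathcal F$. Since $D\omega N^{-2/5}\to0$,
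\begin{equation}\label{eq:det}
 \det\nabla^2\varphi(s)\ge\{1-o(1)\}\Gamma.
\end{equation}

\emph{Step 3: the density ratio.} Let $s'\in\mathcal F$ with $\norm{s'}<2\sigma$. Taylor expansion of $\log f_*$ and $\log\det$, with the identity $\dv V_{s'}+V_{s'}\cdot\nabla\log f_*=-s'$, gives
\begin{align*}
 \log\frac{p_y(s')}{p_y(0)}
 &=-\near w_is'(y_i)-\frac12\near w_i^2Q(s',s')(y_i)+O(N^{1+o(1)}\sigma^3)\\
 &=-\near w_is'(y_i)-\frac N2\norm{s'}^2+o(1).
\end{align*}
In the second line we replaced $y_i$ by $x_i$ in $Q$ and used \eqref{eq:omega2}. The errors $N^{1+o(1)}\sigma^3$ and $N^{3/5}\sigma^2$ tend to zero. In the same way,
\[
 \near w_i\{a(x_i)-a(y_i)\}=\near w_i^2(V_s\cdot\nabla a)(x_i)+o(1)=N\ip sa+o(1).
\]
Use the first expansion at $s'=s$ and $s'=s+a$. We obtain
\begin{equation}\label{eq:cost}
 \log\frac{p_y(s)}{p_y(s+a)}=\near w_ia(x_i)+\frac N2\norm a^2+o(1)\le\Lambda+o(1).
\end{equation}
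The last step uses the hypothesis: by \eqref{eq:shift} and \eqref{eq:omega1}, replacing $a$ by $\omega\Pi h_G$ changes the middle expression by $O(N^{4\delta-2/5})$.

\emph{Step 4: integration.} Put $\sigma'=(1+2N^{-\delta})\sigma$. By \eqref{eq:shift}--\eqref{eq:cost} and \eqref{eq:area}, for every $y$,
\[
 \int_{\norm s<\sigma}1_\Acal(\Phi_s(y))\,p_y(s)\,ds\le\frac{e^{\Lambda+o(1)}}\Gamma\int_{\norm{s'}<\sigma'}p_y(s')\,ds'.
\]
Integrate over $y$ and use \eqref{eq:mass}. The two balls have volume ratio at most $(1+2N^{-\delta})^D=1+o(1)$, so $\PP(X\in\Acal)\le e^{\Lambda+o(1)}/\Gamma$.
\end{proof}

\subsection{Proof of low degree and uniqueness}

\begin{proof}[Proof of Proposition~\ref{prop:tame}]
Put
\[
 J=\lceil(b+1)/\delta\rceil,\qquad\tau=2\,J!,\qquad\rho_j=\tau^j\sqrt{m+J}\quad(1\le j\le J),\qquad\rho=\rho_J.
\]
For a nonzero signed measure $\mu$ on $K$ and $\varrho>S$, call $\gamma$ \emph{$\varrho$-central} if it maximizes $\varrho^{-|\gamma|}|\mu_\gamma|$. The maximum is positive and attained. This is the central index of Wiman--Valiron theory \citep{hayman}. If $\gamma$ is $\varrho$-central and $\gamma'$ is $\varrho'$-central with $S<\varrho'<\varrho$, multiplying the two defining inequalities shows that $|\gamma'|\ge|\gamma|$.

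Call $G$ \emph{wild} if some nonzero $\mu$ with $|\mu|\le G$ has a $\rho$-central index of order at least $m+J$.

\emph{Step 1: a wild measure has $J$ independent directions of intermediate degree.} Let $G$ be wild, with $\mu$ as in the definition. For each $j\le J$, the measure $\mu$ has a $\rho_j$-central index $\beta$ of order at least $m+J$. Choose $\beta_j\le\beta$ coordinatewise with $|\beta_j|=m+j$. A suitable multiple $\mu^j$ of $\theta^{\beta-\beta_j}\mu$ has a bounded density with respect to $G$ and satisfies
\[
 |\mu^j_\gamma|\le\rho_j^{|\gamma|}\quad\text{for all }\gamma,\qquad\mu^j_{\beta_j}=\rho_j^{m+j}.
\]
The $J\times J$ matrix $B_{ij}=\rho_j^{-m}\mu^j_{\beta_i}$ has $|B_{ij}|\le\rho_j^i$ and $B_{jj}=\rho_j^j$. For each permutation $\pi$ other than the identity, the rearrangement inequality gives
\[
 \prod_j\rho_j^{\pi(j)-j}=\tau^{\sum_jj\{\pi(j)-j\}}\le\tau^{-1}.
\]
Hence $\det B\ge\frac12\prod_j\rho_j^j\ge\frac12$. The entries of $B$ are at most $N^{o(1)}$ in absolute value, so Cramer's rule gives the same bound for $B^{-1}$.

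Let $c\in\RR^J$ have $\max_j|c_j|=1$, and put
\[
 \bar\mu=\sum_jc_j\{\mu^j-\mu^j(K)G\}.
\]
Then $\bar\mu(K)=0$ and $|\bar\mu_\gamma|\le2J\rho^{|\gamma|}$. Moreover,
\[
 \max_i|\bar\mu_{\beta_i}|\ge N^{-o(1)}\rho_1^m-JS^{m+J}\ge N^{-o(1)}\sqrt{(m+J)!},
\]
because $\rho_1^2\ge m+J$, $\sqrt{m!}=N^{C_m/2+o(1)}$ and $S^{m+J}=N^{o(1)}$.

Write $u_{\bar\mu}^{(M)}=p\phi/f_*$. Since $\rho^2=o(\log N)$, we have $\norm p_{L^2(\phi)}^2\le4J^2e^{d\rho^2}=N^{o(1)}$. By the last display, the $L^2(\phi)$ distance from $p$ to the polynomials of degree at most $m$ is at least $N^{-o(1)}$. Lemma~\ref{lem:hermite}(a) and (c) now give
\[
 \norm{u^{(M)}_{\bar\mu}}\le N^{o(1)},\qquad
 \dist(u^{(M)}_{\bar\mu},\Ecal_m)\ge N^{-o(1)},\qquad
 [u_{\bar\mu}-u^{(M)}_{\bar\mu}]\le2JN^{-b'}.
\]
Let $\Pi$ project onto $\mathcal F=\Ecal_M\ominus\Ecal_m$. As $c$ ranges over $\RR^J$, the functions $u_{\bar\mu}$ thus form a $J$-dimensional space $U\subset\Ucal_G$ of regular functions, on which $\norm{\Pi u}\ge N^{-o(1)}\norm u$.

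\emph{Step 2: wild maximizers are unlikely.} Let $\Acal$ be the set of datasets in $\Omega$ that have a wild maximizer. Apply Proposition~\ref{prop:cov} with this $\mathcal F$ and $\omega=N^\delta$. Since $h_G\in\Ecal_m$, we may take $\Lambda=0$. By Step 1 we may take $\Gamma=N^{\delta J-o(1)}$. Hence $\PP(X\in\Acal)\le N^{-b}/2$, and $\PP(X\in\Omega\setminus\Acal)\ge1-N^{-b}$. Fix a dataset in $\Omega\setminus\Acal$ for the rest of the proof.

\emph{Step 3: support and regularity.} Let $G$ be a maximizer, and let $\mu\ne0$ have a bounded density with respect to $G$. Then $\mu$ has a $\rho$-central index $\beta$ with $|\beta|<m+J$, and $\mu_\beta\ne0$. The moments of order less than $m+J$ are therefore injective on the space of such measures. This space has dimension at least $k$ whenever $\supp(G)$ contains $k$ points, so
\[
 \#\supp(G)\le\binom{m+J+d}d=O(m^d).
\]
Suppose also that $\mu(K)=0$, and scale $\mu$ so that $|\mu_\beta|=\rho^{|\beta|}$. Then $|\mu_\gamma|\le\rho^{|\gamma|}$ for all $\gamma$, and $|\mu_\beta|\ge\sqrt{\beta!}$ because $\rho^2\ge|\beta|$. Lemma~\ref{lem:hermite}(a) gives $\norm{u_\mu^{(M)}}\ge3^{-M}=N^{-o(1)}$, and Lemma~\ref{lem:hermite}(c) gives $[u_\mu-u_\mu^{(M)}]\le N^{-b'}$. So $u_\mu$ is regular.

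\emph{Step 4: uniqueness.} Let $G_1$ and $G_2$ be maximizers. Their average $G$ is a maximizer too, and strict concavity of the logarithm forces $f_{G_1}(x_i)=f_{G_2}(x_i)$ whenever $w_i>0$. The function $u=u_{G_1-G_2}$ belongs to $\Ucal_G$, so it is regular by Step 3. It vanishes at every observation of positive weight, and Lemma~\ref{lem:loc}(b) gives $\norm u=0$. Hence $G_1=G_2$.
\end{proof}

\end{document}
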